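\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theoremintro}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremOne}{Theorem 1}
\newtheorem*{TheoremTwo}{Theorem 2}
\newtheorem*{TheoremThree}{Theorem 3}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Problem}[Theorem]{Problem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\newcommand{\Z}{\mathbb Z}
\newcommand{\calT}{\mathcal T}
\newcommand{\calK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Containing a free subgroup is not a quasi-isometry invariant}
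\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F65, 43A07; Secondary 20E08, 20E22, 20F69}
\keywords{Quasi-isometry, free subgroup, Tarski number, paradoxical decomposition, amenability, wreath product}

\begin{abstract}
We construct two quasi-isometric finitely generated groups such that the first maps onto a non-Abelian free group and the second has no non-Abelian free subgroups. This answers a question of Farb. The two groups can be chosen to be torsion-free, or to have Tarski numbers $4$ and $5$. The examples come from a general theorem: for every finitely generated non-amenable group $\Gamma$, the wreath product $\Gamma\wr F_2$ is bi-Lipschitz equivalent to an extension of a direct sum of copies of $\Gamma$ by an amenable group. It follows that the amenable groups form the largest class, other than the class of all groups, which contains $\Z$ and is closed under subgroups, quotients, extensions, directed unions and quasi-isometry.
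\end{abstract}
\maketitle

\section{Introduction}

We begin with the equivalence relation studied in this paper. Finitely generated groups will always carry left-invariant word metrics.

\begin{Definition}
Finitely generated groups $G$ and $H$ are \emph{quasi-isometric} if there are a map $\Phi\colon H\to G$ and constants $L\ge 1$, $K\ge 0$ such that every element of $G$ is within distance $K$ of $\Phi(H)$ and
$$L^{-1}d(x,y)-K\le d(\Phi(x),\Phi(y))\le L\,d(x,y)+K\quad\mbox{for all }x,y\in H.$$
They are \emph{bi-Lipschitz equivalent} if one can take $K=0$.
\end{Definition}

Von Neumann observed that an amenable group cannot contain the free group $F_2$ of rank $2$. The converse is false. The first non-amenable group without non-Abelian free subgroups was found by Olshanskii \cite{Ol}, and later examples include free Burnside groups of large odd exponent \cite{Ad} and groups of piecewise projective homeomorphisms \cite{Mo,LM}.

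Amenability is invariant under quasi-isometry by the F{\o}lner criterion. Moreover, Whyte \cite{Wh} proved that every finitely generated non-amenable group can be partitioned into uniformly Lipschitz copies of the $4$-regular tree, whether or not it has a free subgroup. So the presence of such trees does not separate the two kinds of non-amenable groups. Farb asked whether anything in their large-scale geometry does.

\begin{Question}[Farb; see {\cite[Remark~1.4]{EGS}}]\label{q:farb}
Let $G$ and $H$ be quasi-isometric finitely generated groups, and suppose that $G$ contains $F_2$. Must $H$ contain $F_2$?
\end{Question}

This is also a question about the \emph{Tarski number} $\calT(G)$, the least number of pieces in a paradoxical decomposition of a non-amenable group $G$ (see \S~\ref{s:pd}). Indeed, J\'onsson and Dekker showed that the groups containing $F_2$ are exactly those whose Tarski number has the smallest possible value, $4$ (see \cite{Wa,CSGH}). Ershov, Golan and Sapir obtained the following results.

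\begin{Theorem}[{\cite[Theorem~1.3, Theorem~3 and Appendix~B]{EGS}}]\label{t:egs}\leavevmode
\begin{itemize}
\item[(i)] Some finitely generated non-amenable group has finite index subgroups with arbitrarily large Tarski numbers.
\item[(ii)] There are finitely generated groups with Tarski numbers $5$ and $6$.
\end{itemize}
\end{Theorem}

As they point out, (i) shows that the condition $\calT(G)=t$ fails to be a quasi-isometry invariant for some $t>4$. Their argument does not identify $t$, and it cannot apply to $t=4$, since containing $F_2$ passes to subgroups of finite index.

\subsection{Free subgroups and Tarski numbers}
Our main result is that the answer to Question~\ref{q:farb} is negative.

\begin{Theoremintro}\label{t:farb}
There exist bi-Lipschitz equivalent finitely generated groups $G$ and $H$ such that $F_2$ is a retract of $G$, while $H$ has no non-Abelian free subgroups. The pair can be chosen to satisfy any one of the following conditions:
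\begin{itemize}
\item[(a)] $\calT(G)=4$ and $\calT(H)=5$;
\item[(b)] $H$ is an extension of a $3$-group by $\Z$;
\item[(c)] $G$ and $H$ are torsion-free.
\end{itemize}
\end{Theoremintro}

Here and below, an extension of $N$ by $Q$ has $N$ as the normal subgroup. By (a), neither $\calT(G)=4$ nor $\calT(G)=5$ is invariant under quasi-isometry.

\subsection{Wreath products with non-amenable lamps}
Any finitely generated non-amenable group without free subgroups gives rise to a counterexample, because of the next theorem. For a group $\Gamma$ and a set $V$, we write $\Gamma^{(V)}$ for the group of finitely supported functions $V\to\Gamma$.

\begin{Theoremintro}\label{t:wreath}
There exist a $2$-generated group $A$, which is an extension of a locally finite $3$-group by $\Z$, and a transitive action of $A$ on a countable set $V$, such that the following are equivalent for every finitely generated group $\Gamma$:
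\begin{itemize}
\item[(i)] $\Gamma$ is non-amenable;
\item[(ii)] $\Gamma\wr F_2$ and $\Gamma^{(V)}\rtimes A$ are bi-Lipschitz equivalent;
\item[(iii)] $\Gamma\wr F_2$ and $\Gamma^{(V)}\rtimes A$ are quasi-isometric.
\end{itemize}
\end{Theoremintro}

The idea of the proof is as follows. An element of $\Gamma\wr F_2$ consists of a configuration of $\Gamma$-valued lamps on the $4$-regular tree and the position of a lamplighter. Hang the tree from one of its ends, so that each vertex has a parent and three children. The group $A$ acts on the tree and fixes this end. An element of $A$ is described by the position of the lamplighter together with a signpost at each vertex, pointing to one of the children. The signposts at the ancestors of the lamplighter must point towards the lamplighter, while the others may point anywhere.

Thus an element of $\Gamma^{(V)}\rtimes A$ stores a point of $\Gamma$ at each ancestor of the lamplighter and a point of $\Gamma\times\{0,1,2\}$ at every other vertex. A paradoxical decomposition identifies three copies of $\Gamma$ with one copy, moving each point a bounded distance. This allows us to absorb all signposts into the lamps. One step of the lamplighter changes the set of ancestors by a single vertex, located where the step is made, and so the resulting bijection is bi-Lipschitz.

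\begin{Remarks}
(i) Wreath products were first used to disprove the quasi-isometry invariance of algebraic properties by Erschler (Dyubina) \cite{Dy}, who treated virtual solvability and virtual torsion-freeness. Her method replaces the lamp group by a bi-Lipschitz equivalent one. It cannot by itself answer Question~\ref{q:farb}, because a wreath product contains $F_2$ only if one of its two factors does.

(ii) The closest precedent for our construction is the work of Le Boudec \cite{LB}. He encodes a tree automorphism by its local permutations and deduces that certain groups with almost prescribed local action are quasi-isometric to wreath products of finite groups with free groups. Our coordinates in Lemma~\ref{l:coordA} and the twisted subgroup in Definition~\ref{d:H} are of the same kind. In \cite{LB} the two groups act geometrically on a common graph, and both contain $F_2$. What is new here is that we fix an end, which makes the number of available local permutations vary from vertex to vertex, and compensate for this by a paradoxical decomposition.

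(iii) The group $A$ is a classical object: its torsion subgroup is a wreath power of $\Z/3\Z$ in the sense of P.~Hall \cite{Ha}. It is also well known that the stabilizer of an end in the automorphism group of a regular tree is vertex-transitive, amenable as a topological group, and not unimodular; see \cite{SW}.
\end{Remarks}

\subsection{Classes of groups closed under quasi-isometry}
Both the amenable groups and the groups without non-Abelian free subgroups are closed under the four \emph{elementary operations}: taking subgroups, quotients, extensions and directed unions. Call a class of groups $\calK$ \emph{geometric} if it contains every finitely generated group quasi-isometric to a finitely generated member of $\calK$. In view of Theorem~\ref{t:farb}, one might look for a geometric class, closed under these operations, which lies strictly between the two. No such class exists.

\begin{Theoremintro}\label{t:class}
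Let $\calK$ be a geometric class of groups which contains $\Z$ and is closed under the elementary operations. Then either all groups in $\calK$ are amenable, or $\calK$ is the class of all groups.
\end{Theoremintro}

\vskip .12cm
{\bf Organization.} In \S~\ref{sec:prelim} we fix notation and record the consequence of non-amenability that we need. The group $A$ is studied in \S~\ref{sec:A}. In \S~\ref{sec:bilip} we construct the bi-Lipschitz equivalence and prove Theorem~\ref{t:wreath}. Theorems~\ref{t:farb} and \ref{t:class} are deduced in \S~\ref{sec:free}, which ends with an application to uniform non-amenability and some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Wreath products and lamplighter graphs}\label{s:wr}
Let a group $Q$ act on the left on a set $V$, and let $\Gamma$ be a group. Multiplication in $\Gamma^{(V)}\rtimes Q$ is given by
$$(f,a)(g,b)=(f\cdot {}^a g,\,ab),\qquad\mbox{where }{}^a g(v)=g(a^{-1}v).$$
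For $\gamma\in\Gamma$ and $v\in V$, let $[\gamma]_v\in\Gamma^{(V)}$ be the function equal to $\gamma$ at $v$ and to $1$ elsewhere. Thus ${}^a[\gamma]_v=[\gamma]_{av}$. If $Q$ acts on $V=Q$ by left multiplication, we get the wreath product $\Gamma\wr Q$.

\begin{Definition}
Let $S$ be a finite symmetric generating set of $\Gamma$, and let $T$ be a graph with vertex set $V$. The \emph{lamplighter graph} $\Lambda(\Gamma,S,T)$ has vertex set $\Gamma^{(V)}\times V$ and edges of two kinds:
\begin{itemize}
\item[(1)] $(g,v)$ is joined to $(g\cdot[s]_v,v)$ for every $s\in S$;
\item[(2)] $(g,v)$ is joined to $(g,w)$ for every neighbor $w$ of $v$ in $T$.
\end{itemize}
\end{Definition}

\begin{Remark}\label{r:cayley}
Up to isomorphism, this graph depends on $T$ only as an unlabeled graph. If $T$ is the Cayley graph of $F_2$ with respect to a basis, then the multiplication formula shows that $\Lambda(\Gamma,S,T)$ is the Cayley graph of $\Gamma\wr F_2$ with respect to that basis and the elements $[s]_1$, $s\in S$. Hence for any $4$-regular tree $T$, the graph $\Lambda(\Gamma,S,T)$ is isomorphic to a Cayley graph of $\Gamma\wr F_2$. In particular, it is connected.
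\end{Remark}

\subsection{Paradoxical decompositions and bounded bijections}\label{s:pd}
We use the conventions of \cite{EGS}. A \emph{paradoxical decomposition} of a group $\Gamma$ with $m+n$ pieces consists of pairwise disjoint subsets $P_1,\dots,P_m,Q_1,\dots,Q_n$ and elements $g_i,h_j$ of $\Gamma$ such that $\Gamma=\bigcup_i P_ig_i=\bigcup_j Q_jh_j$. By Tarski's theorem \cite{Wa}, every non-amenable group has one. If $\Gamma$ is a non-amenable subgroup of $H$, then $4\le\calT(H)\le\calT(\Gamma)$; see \cite[\S~1]{EGS}.

Let $X$ and $Y$ be subsets of a group. We call a map $\alpha\colon X\to Y$ \emph{bounded} if the set $\{x^{-1}\alpha(x):x\in X\}$ is finite. A composition of bounded maps is bounded. The following lemma is well known (for finitely generated groups it is a special case of the results of \cite{Wh}). It is the only step of our construction that uses non-amenability, so we include the proof.

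\begin{Lemma}\label{l:beta}
Let $\Gamma$ be a non-amenable subgroup of index $3$ in a group $E$. Then there is a bounded bijection $\beta\colon E\to\Gamma$ with $\beta(1)=1$.
\end{Lemma}

\begin{proof}
Take a paradoxical decomposition of $\Gamma$. For $x\in\Gamma$ put $\alpha(x)=xg_i^{-1}$, where $i$ is the least index with $x\in P_ig_i$, and put $\alpha'(x)=xh_j^{-1}$, where $j$ is the least index with $x\in Q_jh_j$. Since the pieces are disjoint, $\alpha$ and $\alpha'$ are bounded injections $\Gamma\to\Gamma$ with disjoint images. Hence $\theta_0=\alpha$, $\theta_1=\alpha'\circ\alpha$ and $\theta_2=\alpha'\circ\alpha'$ are bounded injections with pairwise disjoint images. Write $E=\Gamma c_0\sqcup\Gamma c_1\sqcup\Gamma c_2$. Then $\theta(\gamma c_j)=\theta_j(\gamma)$ defines a bounded injection $\theta\colon E\to\Gamma$.

Now apply the Cantor--Bernstein argument. The set $Y=\bigcup_{n\ge0}\theta^n(E\setminus\Gamma)$ satisfies $\theta(Y)=Y\cap\Gamma$ and $E\setminus Y=\Gamma\setminus Y$. So the map equal to $\theta$ on $Y$ and to the identity on $E\setminus Y$ is a bounded bijection $E\to\Gamma$. Composing it with a transposition of $\Gamma$ if necessary, we can make it fix $1$.
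\end{proof}

\subsection{Groups without free subgroups}
We shall use one more standard fact.

\begin{Lemma}\label{l:nf}
The class of groups not containing $F_2$ is closed under extensions and directed unions. In particular, if $\Gamma$ is in this class, then so is $\Gamma^{(V)}$.
\end{Lemma}

\begin{proof}
The claim about unions holds because $F_2$ is finitely generated. Suppose that $N$ is normal in $H$ and does not contain $F_2$, and let $F\le H$ be isomorphic to $F_2$. Then $F\cap N$ is a cyclic normal subgroup of $F$, hence trivial. So $F$ embeds in $H/N$.
\end{proof}

\section{An amenable group acting on the $4$-regular tree}\label{sec:A}

\subsection{The tree}
From now on $C=\Z/3\Z$, written additively. Let $V$ be the set of pairs $v=(n,x)$, where $n\in\Z$ and $x=(x_i)_{i<n}$ is a sequence of elements of $C$, indexed by the integers less than $n$, with finitely many non-zero terms. We call $h(v)=n$ the \emph{level} of $v$. For $j\in C$, the \emph{child} $v*j$ is the element of level $n+1$ obtained by appending $x_n=j$. The \emph{parent} $p(v)$ is the element of level $n-1$ obtained by deleting $x_{n-1}$. Put $o=(0,0)$ and $o_k=p^k(o)=(-k,0)$ for $k\ge0$. Then $o_{k+1}*0=o_k$.

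Let $T$ be the graph with vertex set $V$ and edges $\{v,p(v)\}$. Write $u\prec v$ if $u=p^k(v)$ for some $k\ge1$, and let $V_u=\{u\}\cup\{v:u\prec v\}$. Every vertex lies in $V_{o_k}$ for all large $k$, so $T$ is connected. It has no cycles, because a vertex of maximal level on a cycle would have two parents. Thus $T$ is a $4$-regular tree. Note also that for every vertex $v$, the sets $V_{p^k(v)}$ increase with $k$ and exhaust $V$.

If $u\prec v$, let $\dir(u,v)$ be the unique $j\in C$ with $v\in V_{u*j}$. For $v=(n,x)$ we have $\dir(u,v)=x_{h(u)}$. Hence, for a fixed $v$,
\begin{equation}\label{eq:almost}
\dir(u,v)=0\quad\mbox{for all but finitely many }u\prec v.
\end{equation}

\begin{Definition}
A function $\rho\colon V\to C$ \emph{points to} a vertex $v$ if $\rho(u)=\dir(u,v)$ for all $u\prec v$.
\end{Definition}

This places no restriction on the value $\rho(v)$.

\subsection{The group $A$}

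\begin{Definition}
Let $A$ be the set of all bijections $a\colon V\to V$ for which there is a finitely supported function $\rho_a\colon V\to C$ such that
\begin{equation}\label{eq:rule}
a(v*j)=(av)*\bigl(j+\rho_a(av)\bigr)\quad\mbox{for all }v\in V,\ j\in C.
\end{equation}
\end{Definition}

The function $\rho_a$ is determined by $a$. For $a,b\in A$, formula \eqref{eq:rule} gives
\begin{align*}
ab(v*j)&=(abv)*\bigl(j+\rho_b(bv)+\rho_a(abv)\bigr),\\
a^{-1}(v*j)&=(a^{-1}v)*\bigl(j-\rho_a(v)\bigr).
\end{align*}
Therefore $A$ is a group, and
\begin{equation}\label{eq:cocycle}
\rho_{ab}(w)=\rho_a(w)+\rho_b(a^{-1}w),\qquad \rho_{a^{-1}}(w)=-\rho_a(aw).
\end{equation}
Every $a\in A$ commutes with $p$, so it is an automorphism of $T$. The number $\chi(a)=h(av)-h(v)$ is the same for adjacent vertices $v$ and hence does not depend on $v$. Clearly $\chi\colon A\to\Z$ is a homomorphism.

Two elements of $A$ will be important. The \emph{shift} $t$ sends $(n,(x_i)_{i<n})$ to $(n+1,(x_{i-1})_{i<n+1})$. It satisfies
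$$\rho_t=0,\qquad to=o*0,\qquad \chi(t)=1.$$
The \emph{rotation} $\sigma$ adds $1$ to the term $x_0$ of every vertex $v$ with $o\prec v$, and fixes all other vertices. It has order $3$ and fixes $o$, and $\rho_\sigma$ equals $1$ at $o$ and $0$ elsewhere.

\begin{Remark}\label{r:rec}
(i) If $\rho_a$ and $av$ are known, then so are the images under $a$ of the parent and the children of $v$. Since $T$ is connected, $a$ is determined by $\rho_a$ and the image of one vertex.

(ii) Given $\rho\colon V\to C$ and $u,u'\in V$, there is a unique map $a\colon V_u\to V_{u'}$ such that $au=u'$ and $a(v*j)=(av)*(j+\rho(av))$ for all $v\in V_u$ and $j\in C$. It is defined level by level. It is a bijection, since it maps the children of each $v$ bijectively onto the children of $av$.
\end{Remark}

\begin{Lemma}\label{l:coordA}
The map $a\mapsto(\rho_a,ao)$ is a bijection from $A$ onto the set of pairs $(\rho,v)\in C^{(V)}\times V$ such that $\rho$ points to $v$. In particular, $A$ acts transitively on $V$.
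\end{Lemma}

\begin{proof}
Let $a\in A$ and $v=ao$, so that $ao_k=p^k(v)$. Applying \eqref{eq:rule} to $o_{k+1}*0=o_k$, we get
$$p^k(v)=p^{k+1}(v)*\rho_a(p^{k+1}(v))\quad\mbox{for all }k\ge0.$$
This says that $\rho_a$ points to $v$. The map is injective by Remark~\ref{r:rec}(i).

Conversely, let $\rho\in C^{(V)}$ point to $v$, and let $a_k\colon V_{o_k}\to V_{p^k(v)}$ be the bijection from Remark~\ref{r:rec}(ii). Then
$$a_{k+1}(o_k)=a_{k+1}(o_{k+1}*0)=p^{k+1}(v)*\rho(p^{k+1}(v))=p^k(v),$$
so by uniqueness $a_{k+1}$ extends $a_k$. Both the domains and the images of the maps $a_k$ exhaust $V$. Hence their union is an element $a\in A$, and it satisfies $\rho_a=\rho$ and $ao=v$.

Finally, by \eqref{eq:almost}, for every vertex $v$ there is a finitely supported function pointing to $v$. This gives transitivity.
\end{proof}

\begin{Lemma}\label{l:locfin}
The group $\ker\chi$ is a locally finite $3$-group, and $A=\ker\chi\rtimes\la t\ra$. In particular, $A$ is amenable.
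\end{Lemma}

\begin{proof}
For $k\ge1$ let $B_k=\{v\in V_{o_k}:h(v)<k\}$. These finite sets increase and exhaust $V$. Put
$$A_k=\{a\in A: ao_k=o_k,\ \supp\rho_a\subseteq B_k\}\subseteq\ker\chi.$$
An element of $A$ fixing $o_k$ preserves $B_k$, so $A_k$ is a subgroup by \eqref{eq:cocycle}. Clearly $A_k\subseteq A_{k+1}$.

The map $a\mapsto\rho_a$ is injective on $A_k$ by Remark~\ref{r:rec}(i). Every function $\rho$ supported in $B_k$ is in its image: take the bijection $V_{o_k}\to V_{o_k}$ from Remark~\ref{r:rec}(ii) and extend it by the identity. Thus $|A_k|=3^{|B_k|}$.

If $\chi(a)=0$, then $ao$ has level $0$, so $ao_k=p^k(ao)=o_k$ for all large $k$. Hence $a\in A_k$ for all large $k$, and $\ker\chi=\bigcup_kA_k$. The remaining assertions follow since $\chi(t)=1$.
\end{proof}

\section{The bi-Lipschitz equivalence}\label{sec:bilip}

In this section we prove Theorem~\ref{t:wreath}. We work in a slightly more general setting, which will also produce torsion-free examples. Fix a finitely generated group $E$ and an epimorphism $\eps\colon E\to C$, and put $\Gamma=\ker\eps$. This subgroup has index $3$, so it is finitely generated. The basic case is $E=\Gamma\times C$, where an element of $E$ is a lamp together with a signpost.

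\subsection{The group $H(E,\eps)$}

\begin{Definition}\label{d:H}
Let $H(E,\eps)=\{(f,a)\in E^{(V)}\rtimes A:\ \eps\circ f=\rho_a\}$.
\end{Definition}

By \eqref{eq:cocycle}, this is a subgroup of $E^{(V)}\rtimes A$. Every finitely supported function $V\to C$ lifts to an element of $E^{(V)}$, so the projection to $A$ gives an exact sequence
\begin{equation}\label{eq:ses}
1\to\Gamma^{(V)}\to H(E,\eps)\to A\to1.
\end{equation}
If $E=\Gamma\times C$ and $\eps$ is the second projection, then the $C$-component of $f$ is determined by $a$, and forgetting it gives an isomorphism
\begin{equation}\label{eq:split}
H(\Gamma\times C,\eps)\cong\Gamma^{(V)}\rtimes A.
\end{equation}

The group $H(E,\eps)$ contains the elements
$$\tau=(1,t)\qquad\mbox{and}\qquad\iota(e)=([e]_o,\sigma^{\eps(e)}),\quad e\in E.$$
Since $\sigma$ fixes $o$, the map $\iota\colon E\to H(E,\eps)$ is an injective homomorphism.

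By Lemma~\ref{l:coordA}, the map $(f,a)\mapsto(f,ao)$ is a bijection from $H(E,\eps)$ onto the set of pairs $(f,v)\in E^{(V)}\times V$ such that
\begin{equation}\label{eq:adm}
\eps(f(u))=\dir(u,v)\quad\mbox{for all }u\prec v.
\end{equation}
We denote by $\la f,v\ra$ the element of $H(E,\eps)$ corresponding to such a pair. The next lemma says that right multiplication by $\iota(e)$ changes $f$ at the position of the lamplighter, and that right multiplication by $\tau$ makes the lamplighter follow the signpost.

\begin{Lemma}\label{l:moves}
For all $\la f,v\ra\in H(E,\eps)$ and $e\in E$ we have
$$\la f,v\ra\,\iota(e)=\la f\cdot[e]_v,\ v\ra\qquad\mbox{and}\qquad\la f,v\ra\,\tau=\la f,\ v*\eps(f(v))\ra.$$
\end{Lemma}

\begin{proof}
Let $\la f,v\ra=(f,a)$, so that $ao=v$ and $\rho_a=\eps\circ f$. Then $(f,a)\iota(e)=(f\cdot[e]_v,a\sigma^{\eps(e)})$, and $a\sigma^{\eps(e)}o=v$. Also $(f,a)\tau=(f,at)$, and by \eqref{eq:rule} we have $ato=a(o*0)=v*\rho_a(v)=v*\eps(f(v))$.
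\end{proof}

\subsection{Absorbing the signposts}

\begin{Theorem}\label{t:bilip}
Suppose that $\Gamma=\ker\eps$ is non-amenable. Then $H(E,\eps)$ is generated by $\iota(E)$ and $\tau$, and it is bi-Lipschitz equivalent to $\Gamma\wr F_2$.
\end{Theorem}

\begin{proof}
Write $H=H(E,\eps)$. Choose finite symmetric generating sets $R$ of $E$ and $S$ of $\Gamma$, and let $\Lambda=\Lambda(\Gamma,S,T)$. By Remark~\ref{r:cayley}, it suffices to show that $\iota(R)\cup\{\tau\}$ generates $H$ and to find a bi-Lipschitz bijection from $H$ to the vertex set of $\Lambda$.

\vskip .12cm
{\it Step 1: the bijection.} Let $\beta\colon E\to\Gamma$ be given by Lemma~\ref{l:beta}. For $j\in C$ choose $c_j\in\eps^{-1}(j)$, with $c_0=1$. Define $\Phi\colon H\to\Gamma^{(V)}\times V$ by $\Phi(\la f,v\ra)=(g,v)$, where
\begin{equation}\label{eq:Phi}
g(u)=\begin{cases}
f(u)\,c_{\dir(u,v)}^{-1}&\mbox{if }u\prec v,\\[2pt]
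\beta(f(u))&\mbox{otherwise.}
\end{cases}
\end{equation}
Fix $v$. If $u\prec v$, then the values of $f(u)$ allowed by \eqref{eq:adm} form the coset $\Gamma c_{\dir(u,v)}$. For all other $u$ they form the whole group $E$. In both cases \eqref{eq:Phi} is a bijection from the set of allowed values onto $\Gamma$; call it $\beta_{u,v}$. By \eqref{eq:almost}, and since $\beta(1)=c_0=1$, for all but finitely many $u$ the value $1$ is allowed and $\beta_{u,v}(1)=1$. Hence $f$ is finitely supported if and only if $g$ is. Thus $\Phi$ is well defined and bijective.

We need two properties of $\Phi$. First, the set
$$D=\{x^{-1}\beta(x):x\in E\}\cup\{c_j^{-1}:j\in C\}$$
is finite, and
\begin{equation}\label{eq:close}
\mbox{if }\Phi(\la f,v\ra)=(g,v),\mbox{ then }g(u)\in f(u)D\mbox{ for all }u\in V.
\end{equation}
Second, suppose that $v'$ is either $v$ or a child of $v$, and let $u\ne v$. Then $u\prec v$ if and only if $u\prec v'$, and in that case $\dir(u,v)=\dir(u,v')$. So $\beta_{u,v}=\beta_{u,v'}$. Consequently, if $\Phi(\la f,v\ra)=(g,v)$ and $\Phi(\la f',v'\ra)=(g',v')$ for such $v$ and $v'$, then
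\begin{equation}\label{eq:local}
f(u)=f'(u)\iff g(u)=g'(u)\qquad\mbox{for every }u\ne v.
\end{equation}

Let $M$ be the largest $R$-length of an element of the finite set $D(S\cup\{1\})D^{-1}$. Let $N$ be the largest $S$-length of an element of the finite set $\Gamma\cap D^{-1}(R\cup\{1\})D$.

\vskip .12cm
{\it Step 2: $H$ is finitely generated and $\Phi^{-1}$ is Lipschitz.} The endpoints of any edge of $\Lambda$ can be ordered as $(g,v)$, $(g',v')$ so that one of the following holds:
\begin{itemize}
\item[(1)] $v'=v$ and $g'=g\cdot[s]_v$ for some $s\in S$;
\item[(2)] $v'=v*j$ for some $j\in C$, and $g'=g$.
\end{itemize}
Let $x=\la f,v\ra$ and $x'=\la f',v'\ra$ be their preimages under $\Phi$. By \eqref{eq:local}, we have $f'=f\cdot[e]_v$ with $e=f(v)^{-1}f'(v)$. By \eqref{eq:close},
$$e\in D\,g(v)^{-1}g'(v)\,D^{-1}\subseteq D(S\cup\{1\})D^{-1},$$
so $e$ has $R$-length at most $M$. Lemma~\ref{l:moves} gives $x\,\iota(e)=\la f',v\ra$. In case (1) this element is $x'$. In case (2), condition \eqref{eq:adm} for $x'$ gives $\eps(f'(v))=\dir(v,v*j)=j$, and therefore
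$$x\,\iota(e)\,\tau=\la f',v\ra\,\tau=\la f',v*j\ra=x'.$$
In both cases $x^{-1}x'$ is a product of at most $M+1$ elements of $\iota(R)\cup\{\tau\}$. Since $\Lambda$ is connected and $\Phi$ is bijective, this set generates $H$. With respect to the corresponding word metric, $\Phi^{-1}$ is $(M+1)$-Lipschitz.

\vskip .12cm
{\it Step 3: $\Phi$ is Lipschitz.} Let $x=\la f,v\ra$, and let $x'=\la f',v'\ra$ be either $x\,\iota(r)$ with $r\in R$ or $x\tau$. By Lemma~\ref{l:moves}, $v'$ is $v$ or a child of $v$, the functions $f$ and $f'$ agree outside $v$, and $f(v)^{-1}f'(v)\in R\cup\{1\}$. Write $\Phi(x)=(g,v)$ and $\Phi(x')=(g',v')$. By \eqref{eq:local}, we have $g'=g\cdot[\gamma]_v$ with $\gamma=g(v)^{-1}g'(v)\in\Gamma$. By \eqref{eq:close},
$$\gamma\in D^{-1}f(v)^{-1}f'(v)\,D\subseteq D^{-1}(R\cup\{1\})D,$$
so $\gamma$ has $S$-length at most $N$. Thus at most $N$ edges of the first kind lead from $(g,v)$ to $(g',v)$, and at most one edge of the second kind leads from there to $(g',v')$. Hence $\Phi$ is $(N+1)$-Lipschitz.
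\end{proof}

\subsection{Proof of Theorem~\ref{t:wreath}}
We restate the theorem with the group $A$ and the set $V$ made explicit.

\begin{TheoremTwo}
The group $A$ from \S~\ref{sec:A} is generated by $t$ and $\sigma$, is an extension of a locally finite $3$-group by $\Z$, and acts transitively on $V$. For a finitely generated group $\Gamma$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is non-amenable;
\item[(ii)] $\Gamma\wr F_2$ and $\Gamma^{(V)}\rtimes A$ are bi-Lipschitz equivalent;
\item[(iii)] $\Gamma\wr F_2$ and $\Gamma^{(V)}\rtimes A$ are quasi-isometric.
\end{itemize}
\end{TheoremTwo}

\begin{proof}
Applying Theorem~\ref{t:bilip} to $E=F_2\times C$ and projecting the generators to $A$, we see that $t$ and $\sigma$ generate $A$. The other claims about $A$ are contained in Lemmas~\ref{l:coordA} and \ref{l:locfin}. In particular, $\Gamma^{(V)}\rtimes A$ is finitely generated for every finitely generated $\Gamma$.

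Theorem~\ref{t:bilip} and \eqref{eq:split} show that (i) implies (ii), and (ii) obviously implies (iii). If $\Gamma$ is amenable, then $\Gamma^{(V)}\rtimes A$ is amenable and $\Gamma\wr F_2$ is not. Since amenability is a quasi-isometry invariant, (iii) implies (i).
\end{proof}

\section{Free subgroups, Tarski numbers and geometric classes}\label{sec:free}

\subsection{Proof of Theorem~\ref{t:farb}}
The group $A$ has torsion, but the extension \eqref{eq:ses} need not split. The next lemma takes advantage of this.

\begin{Lemma}\label{l:tf}
If $E$ is torsion-free, then so is $H(E,\eps)$.
\end{Lemma}

\begin{proof}
Suppose that $(f,a)^n=1$ for some $(f,a)\in H(E,\eps)$ and $n\ge1$. Then $\chi(a)=0$, so $a$ fixes $o_k$ for all large $k$, as in the proof of Lemma~\ref{l:locfin}. Let $v$ be any vertex fixed by $a$. The first component of $(f,a)^n$ takes the value $f(v)^n$ at $v$, so $f(v)=1$. Hence $\rho_a(v)=\eps(f(v))=0$, and by \eqref{eq:rule} $a$ fixes the children of $v$. By induction, $a$ fixes $V_{o_k}$ pointwise and $f$ is trivial on $V_{o_k}$, for all large $k$. Thus $(f,a)=1$.
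\end{proof}

\begin{TheoremOne}
There exist bi-Lipschitz equivalent finitely generated groups $G$ and $H$ such that $F_2$ is a retract of $G$, while $H$ has no non-Abelian free subgroups. The pair can be chosen to satisfy any one of the following conditions:
\begin{itemize}
\item[(a)] $\calT(G)=4$ and $\calT(H)=5$;
\item[(b)] $H$ is an extension of a $3$-group by $\Z$;
\item[(c)] $G$ and $H$ are torsion-free.
\end{itemize}
\end{TheoremOne}

\begin{proof}
Let $E$ be a finitely generated group with an epimorphism $\eps\colon E\to C$ whose kernel $\Gamma$ is non-amenable and does not contain $F_2$. Put
$$G=\Gamma\wr F_2\qquad\mbox{and}\qquad H=H(E,\eps).$$
By Theorem~\ref{t:bilip}, these groups are finitely generated and bi-Lipschitz equivalent. Clearly $F_2$ is a retract of $G$. By \eqref{eq:ses} and Lemmas~\ref{l:nf} and \ref{l:locfin}, $H$ does not contain $F_2$. It remains to choose $E$ and $\eps$.

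(a) By Theorem~\ref{t:egs}(ii), there is a finitely generated group $\Gamma$ with $\calT(\Gamma)=5$. It does not contain $F_2$, by the J\'onsson--Dekker theorem. Take $E=\Gamma\times C$. The same theorem gives $\calT(G)=4$ and $\calT(H)\ne4$. Since $\Gamma$ embeds in $H$, we have $4\le\calT(H)\le5$, so $\calT(H)=5$.

(b) Let $\Gamma$ be the free Burnside group of rank $2$ and exponent $729=3^6$, and take $E=\Gamma\times C$. The exponent is odd and at least $665$, so $\Gamma$ is non-amenable by Adian's theorem \cite{Ad}. By \eqref{eq:split} and Lemma~\ref{l:locfin}, $H$ is an extension of the $3$-group $\Gamma^{(V)}\rtimes\ker\chi$ by $\Z$.

(c) Let $\Delta$ be the Lodha--Moore group \cite{LM}. It is finitely generated and non-amenable, and it does not contain $F_2$ \cite{Mo,LM}. It is torsion-free, since it consists of orientation-preserving homeomorphisms of the real line. Take $E=\Delta\times\Z$, and let $\eps$ reduce the second coordinate modulo $3$. Then $\Gamma=\Delta\times3\Z$ is non-amenable, torsion-free and does not contain $F_2$. The group $G$ is torsion-free because $\Gamma^{(F_2)}$ and $F_2$ are, and $H$ is torsion-free by Lemma~\ref{l:tf}.
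\end{proof}

\subsection{Proof of Theorem~\ref{t:class}}

\begin{TheoremThree}
Let $\calK$ be a geometric class of groups which contains $\Z$ and is closed under the elementary operations. Then either all groups in $\calK$ are amenable, or $\calK$ is the class of all groups.
\end{TheoremThree}

\begin{proof}
Suppose that $\calK$ contains a non-amenable group. That group has a finitely generated non-amenable subgroup $\Gamma$, which also lies in $\calK$. Taking extensions and a directed union, we get $\Gamma^{(V)}\in\calK$. Since $\Z\in\calK$, the class contains $C$ and hence all finite $3$-groups. So it contains $A$, by Lemma~\ref{l:locfin}, and therefore $\Gamma^{(V)}\rtimes A$. By Theorem~\ref{t:wreath}, it contains $\Gamma\wr F_2$. Passing to subgroups, we obtain all free groups of finite rank. Their quotients are all finitely generated groups, and every group is a directed union of these.
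\end{proof}

\subsection{Further results and open questions}
For a finite generating set $X$ of a group and a finite subset $F$, let $\partial_XF$ be the set of $y\in F$ such that $yx\notin F$ for some $x\in X\cup X^{-1}$. A finitely generated group is \emph{uniformly non-amenable} \cite{A+} if there is $c>0$ such that $|\partial_XF|\ge c|F|$ for all $X$ and $F$. The groups in Theorem~\ref{t:wreath} show that this property is not preserved by quasi-isometries either.

\begin{Proposition}
For every finitely generated group $\Gamma$, the group $\Gamma\wr F_2$ is uniformly non-amenable, while $\Gamma^{(V)}\rtimes A$ is not.
\end{Proposition}

\begin{proof}
It is shown in \cite{A+} that $F_2$ is uniformly non-amenable, and that so is every finitely generated group with a uniformly non-amenable quotient. This gives the first claim.

Let $s_1,\dots,s_k$ generate $\Gamma$, and let $\eta>0$. Since $A$ and cyclic groups are amenable, there are non-empty finite sets $P\subseteq A$ and $I_i\subseteq\la s_i\ra$ with $|\partial_{\{t,\sigma\}}P|\le\eta|P|$ and $|\partial_{\{s_i\}}I_i|\le\eta|I_i|$. Choose vertices $u_1,\dots,u_k$ whose levels are so far apart that the sets $Pu_i$ are pairwise disjoint. Since $A$ is transitive on $V$, the set
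$$X=\{t,\sigma,[s_1]_{u_1},\dots,[s_k]_{u_k}\}$$
generates $\Gamma^{(V)}\rtimes A$.

Let $F$ consist of all $(f,a)$ such that $a\in P$, $f(w)\in I_i$ for $w\in Pu_i$, and $f(w)=1$ for all other $w$. Right multiplication by $t^{\pm1}$ or $\sigma^{\pm1}$ changes only $a$. Right multiplication by $[s_i]_{u_i}^{\pm1}$ only multiplies $f(au_i)$ by $s_i^{\pm1}$. Therefore $|\partial_XF|\le(k+1)\eta|F|$. As $\eta$ is arbitrary, the second claim follows.
\end{proof}

Our examples are not finitely presented. Indeed, $\Gamma\wr F_2$ is not finitely presented for $\Gamma\ne1$ \cite{Ba}, and finite presentability is a quasi-isometry invariant. So we leave the following restricted form of Question~\ref{q:farb} open.

\begin{Problem}
Is containing $F_2$ a quasi-isometry invariant of finitely presented groups?
\end{Problem}

In Theorem~\ref{t:farb}(b) every commutator in $H$ has finite order. However, these orders are unbounded, and the element $\tau$ of infinite order is essential to the construction.

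\begin{Problem}
Can a finitely generated group containing $F_2$ be quasi-isometric to a torsion group? Can it be quasi-isometric to a group satisfying a non-trivial law?
\end{Problem}

\end{document}
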